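\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,a4wide}

\def\Zm{{\mathbb Z}}
\def\Qm{{\mathbb Q}}
\def\Rm{{\mathbb R}}
\def\Tm{{\mathbb T}}
\def\leq{\leqslant}
\def\geq{\geqslant}
\def\mM{{\mathcal M}}
\def\mA{{\mathcal A}}
\def\mE{{\mathcal E}}
\def\mT{{\mathcal T}}
\DeclareMathOperator{\dec}{dec}
\DeclareMathOperator{\dist}{dist}
\newenvironment{stat}[1]{\par\smallskip\noindent\textsc{#1. }\itshape}{\par\smallskip}
\numberwithin{equation}{section}

\title[Quasi-periodic solutions of the forced Burgers equation]
{Quasi-periodic asymptotic behaviour for the Burgers equation with analytic time-periodic forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On the circle, entropy solutions of the inviscid Burgers equation with time-periodic forcing converge to periodic states. We show that on tori of large dimension they can converge to quasi-periodic states, even when the forcing is real analytic. Every non-resonant vector of real algebraic numbers occurs as a frequency vector. In our examples these frequencies are present in the limit for an open set of averages and an open dense set of initial potentials. As a corollary, the Mather quotient of a real analytic Lagrangian need not be totally disconnected.
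\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
We write $\Tm=\Rm/\Zm$, and $\|\varphi\|$ for the distance from $\varphi\in\Tm^k$ to $0$ induced by the supremum norm. Analytic means real analytic. If $f$ depends on time and space, $f_t$ is its restriction to time $t$ and $\nabla f$ is its gradient in space. The letter $C$ stands for constants which may change from line to line.

\subsection{}
Given a smooth potential $V:\Tm\times\Tm^N\to\Rm$, the forced Burgers equation is
\[
\partial_t y+\nabla\big(\tfrac12|y|^2+V(t,x)\big)=0. \tag{$B$}
\]
Its entropy solutions of average $c\in\Rm^N$ are the vector fields $y=c+\nabla u$, where $u$ is a viscosity solution of
\[
\partial_t u+\tfrac12|c+\nabla u|^2+V(t,x)=0. \tag{$HJc$}
\]
Each continuous initial potential $u_0$ generates exactly one solution. Let $E$ be the operator $y_0\mapsto y_1$, and let $\Omega(y)$ be the set of limit points in $L^1$ of the sequence $(y_n)_{n\geq1}$. This compact $E$-invariant set describes the asymptotic behaviour of $y$.

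\subsection{}
When $V$ does not depend on time, $\Omega(y)$ is a point in every dimension; see Fathi \cite{F} and Roquejoffre \cite{R}. Fathi and Mather \cite{FM} showed that convergence can fail for time-periodic Lagrangians. On the circle, Bernard \cite{Be1} proved that $\Omega(y)$ is always a periodic orbit; see also \cite{Be2,BR}. In particular the limit has no irrational frequency, even when the minimizing orbits have an irrational rotation number.

In higher dimension $E$ acts on $\Omega(y)$ as an isometry for a suitable distance \cite{Ch1}. So solutions are asymptotically almost periodic, and the problem is to know which frequencies occur. Charfi \cite{Ch2} constructed Tonelli Hamiltonians, in every dimension at least two, with recurrent solutions which are not periodic. The limit sets in these examples are odometers, so their frequencies are still rational. To our knowledge, no smooth Tonelli Hamiltonian was known to produce an irrational frequency. We show that irrational frequencies occur for $(B)$ itself, with analytic forcing, and in any number.

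\subsection{}\label{main}
From now on $\alpha=(\alpha_1,\dots,\alpha_k)$, $k\geq 1$, is a vector of real algebraic numbers such that $1,\alpha_1,\dots,\alpha_k$ are linearly independent over $\Qm$.

\begin{stat}{Theorem}
For every large enough $N$, there exist an analytic potential $V:\Tm\times\Tm^N\to\Rm$ and a non-empty open set $O\subset\Rm^N$ such that the following holds for each $c\in O$.

i. There is a Lipschitz function $\Psi:\Tm^k\times\Tm\times\Tm^N\to\Rm$ such that
\[
(t,x)\longmapsto\Psi(\varphi+t\alpha,t,x)
\]
is a viscosity solution of $(HJc)$ for every $\varphi\in\Tm^k$. The map $\varphi\mapsto c+\nabla\Psi(\varphi,0,\cdot)$ embeds $\Tm^k$ in $L^1$, and conjugates the rotation by $\alpha$ to $E$.

ii. There is an open set $\mathcal G\subset C^0(\Tm^N)$, whose trace on $C^r(\Tm^N)$ is dense for every $0\leq r\leq\infty$, with the following property. If $u_0\in\mathcal G$, then there is a continuous surjection $\pi:\Omega(y)\to\Tm^k$ such that $\pi\circ E=\pi+\alpha$.
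\end{stat}

So, for these equations, the typical solution of average $c\in O$ converges neither to a periodic state nor to an odometer. The dimension given by the proof is very large, and we do not know the smallest possible one. The forcing is special, and we make no claim about generic forcings.

\subsection{}\label{cor}
The construction has a consequence in Aubry--Mather theory. Let $L$ be an autonomous Tonelli Lagrangian on a closed manifold, normalized so that its critical value is zero. The Peierls barrier $h_\infty(a,a')$ is the lower limit, as $t\to\infty$, of the minimal action from $a$ to $a'$ in time $t$. On the Aubry set $\{a: h_\infty(a,a)=0\}$, the function $\delta(a,a')=h_\infty(a,a')+h_\infty(a',a)$ is a pseudo-distance. The associated compact metric space is the Mather quotient.

Mather \cite{M2} asked whether it is totally disconnected when $L$ is $C^\infty$. This holds in low dimension and for several classes of Lagrangians \cite{M1,So,FFR}. The examples of \cite{BIK,M2} have only finite smoothness. The answer is negative even in the analytic category.

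\begin{stat}{Corollary}
For each $k\geq 1$, there is an autonomous analytic Tonelli Lagrangian on a closed manifold whose Mather quotient contains a compact connected set admitting a Lipschitz map onto $\Tm^k$.
\end{stat}

\subsection{}
The theorem rests on the construction of a clock which is expensive to reset. By this we mean a compact set $K$ of minimizing orbits, with a phase $S:K\to\Tm^k$ advancing at speed $\alpha$, such that a curve which leaves $K$ and returns with a phase error $\varepsilon$ has action at least proportional to $\varepsilon$. A rotation is not such a clock, since a slow drift costs almost nothing. As a jump of length $r$ costs at most $Cr^2$, the phase has to be a function of Whitney type on a fractal set, and the small gaps of this set have to be costly to cross. A smooth potential is too flat near such a set to guard its gaps.

We guard them by the dynamics. The clock is a Turing machine whose tape is coded by a point of a Cantor set. The machine keeps checking that this point is in the Cantor set, to all depths, and it continues the shallow checks while a deep one is in progress. The construction uses exact cancellations between affine maps. They survive in the analytic category because we realize these maps as the holonomy of a flat bundle.

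\subsection{}
Several ideas are borrowed. The recursion of the machine goes back to Hooper \cite{Ho}, and is close to that of the machine of Cassaigne, Ollinger and Torres-Avil\'es \cite{COT}. The coding of a tape by affine maps is due to Moore \cite{Mo}. Computing on a register which is already in use, and restoring it afterwards, is the idea of catalytic computation \cite{Cat}. The way Pisot numbers produce eigenvalues is classical for substitutions \cite{Host}. Tao \cite{Tao} used Nash's embedding theorem to realize flows in mechanical systems.

Section \ref{machine} describes the machine. In Section \ref{affine} we turn it into an affine system and prove the main estimate. Section \ref{flow} produces an analytic flow, and Section \ref{burgers} contains the proofs of Theorem \ref{main} and Corollary \ref{cor}.

\section{A recursive machine}\label{machine}

\subsection{}\label{pisot}
We begin with the arithmetic data. Let $\mathbf 1$ be the vector whose coordinates are all equal to $1$.

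\begin{stat}{Lemma}
There exist a square matrix $M$ whose entries are even integers at least $6$, an integer $D\geq1$ and $\theta\in\,]0,1[$ such that every coordinate $P(j)$ of $(I+M)^j\mathbf 1$ satisfies
$\|P(j)D\alpha\|\leq C\theta^j$ for all $j\geq 0$.
\end{stat}

\begin{proof}
The real number field $\Qm(\alpha_1,\dots,\alpha_k)$ is generated by a Pisot unit, that is, an algebraic unit $\beta>1$ whose other conjugates have modulus less than one \cite[Chapter 5]{Pisot}. Let $M_0\in GL_r(\Zm)$ be its companion matrix. The matrices $\beta^{-n}M_0^n$ converge to a projector of rank one. This projector is conjugate to a matrix with positive entries, by a real matrix $R$. By openness and scaling we can take $R$ with integer entries.

Let $n$ be a large multiple of the order of $M_0$ modulo $2\det R$. Then $M=R^{-1}(M_0^n-I)R$ has even integer entries, all at least $6$. The matrix $I+M$ has the simple eigenvalue $\beta^n$, and its other eigenvalues have modulus less than some $\theta<1$. Hence $\beta^{nm}P(j)-P(j+m)=O(\theta^j)$ for each $m\geq 0$. It follows that $\|aP(j)\|=O(\theta^j)$ for each $a\in\Zm[\beta^n]$. The number $\beta^n$ still generates the field, since it differs from its images under the other embeddings. We choose $D$ such that $D\alpha_i\in\Zm[\beta^n]$ for all $i$.
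\end{proof}

We set $\alpha'=D\alpha$. We denote by $\ell$ the sum of the entries of $M$, and we set $b=20\ell$.

\subsection{}\label{rules}
The elements of $\{1,\dots,\ell\}$ are called \emph{passes}. We cut this set into consecutive intervals $Q_1,\dots,Q_r$, called \emph{lists}, the length of $Q_m$ being the sum of the $m$-th row of $M$. Each list has even length at least $6$, so it starts with an odd pass and ends with an even one. The \emph{rank} of a pass is its place in its list. We fix a map $\lambda$ from passes to $\{1,\dots,r\}$ which takes the value $m'$ exactly $M_{mm'}$ times on $Q_m$. Let $q^*$ be the first pass of the list $Q_{\lambda(q)}$.

A \emph{configuration} is a triple $\omega=(q,A,B)$, where $q$ is a pass and $A,B$ are infinite words on the alphabet $\{0,\dots,\ell\}$. The letter $0$ is the \emph{blank}, and the other letters are \emph{markers}. The machine is the map $F$ given by the following rules.
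\[
\begin{array}{lll}
(R1)&(q,0A,B)\mapsto(q^*,B,qA)&\text{if $q$ is odd;}\\
(R2)&(q,A,0B)\mapsto(q^*,B,qA)&\text{if $q$ is even;}\\
(R3)&(q,A,B)\mapsto(q+1,A,B)&\text{if $q$ is odd and $A$ starts with a marker, or if $q$ is even,}\\
&&\text{not last in its list, and $B$ starts with a marker;}\\
(R4)&(q,A,pB)\mapsto(p,B,0A)&\text{if $q$ is last in its list and $p$ is odd;}\\
(R5)&(q,A,pB)\mapsto(p,0B,A)&\text{if $q$ is last in its list and $p\neq0$ is even.}
\end{array}
\]
Exactly one rule applies to each configuration, and $F$ is continuous for the product topology. We refer to $(R1)$, $(R2)$ as \emph{calls} and to $(R4)$, $(R5)$ as \emph{returns}.

One should picture a bi-infinite tape with a head between two cells. The word $A$ is in front of the head and $B$ is behind it. In $(R1)$ and $(R5)$ the head rewrites an adjacent cell and turns around. In $(R2)$ and $(R4)$ it turns around and crosses one cell, rewriting it.

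\subsection{}\label{run}
The \emph{block} of a configuration is the maximal interval of blank cells around the head. Its length $j\in\{0,1,\dots,\infty\}$ is the \emph{size}. The number $i\leq j$ of blanks at the start of $B$ is the \emph{position}. The markers which bound the block behind and in front of the head are the \emph{near wall} and the \emph{far wall}. A configuration of position $0$ is a \emph{tick}. A call leads to a tick, and a configuration which is not a tick is followed by a call, possibly after one application of $(R3)$. So there is a tick among any three consecutive configurations.

Start from a tick $(q,A,B)$ of finite size $j$, where $q$ is first in its list. By induction on $j$, the machine behaves as follows.
\begin{itemize}
\item It goes through the passes of the list in order, and reaches $(q',A,B)$, where $q'$ is last in the list. We call this piece of orbit a \emph{run} of size $j$. During it the head stays in the block.
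\item An odd pass moves the head from position $0$ to position $j$. The move from $i$ to $i+1$ consists of $(R1)$, a run of size $i$, and $(R4)$.
\item An even pass moves the head from position $j$ to position $0$. The move from $i+1$ to $i$ consists of $(R2)$, a run of size $i$, and $(R5)$.
\end{itemize}
The description of the moves remains valid at finite positions in an infinite block. Every configuration of finite size occurs in a run on its block. After that run, a return erases the near wall. This gives a strictly larger block, in which the position is $j+1$ if the new pass is odd, and $j$ if it is even.

Let $P_q(j)$ be the number of ticks during the pass $q$ of a run of size $j$, inner runs included. We have $P_q(0)=1$ and
\[
P_q(j+1)=P_q(j)+\sum_{p\in Q_{\lambda(q)}}P_p(j).
\]
So $P_q(j)$ is the coordinate of index $\lambda(q)$ of $(I+M)^j\mathbf 1$, and
\begin{equation}\label{small}
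P_q(j)\leq b^j,\qquad \|P_q(j)\alpha'\|\leq C\theta^j.
\end{equation}

\subsection{}\label{often}
Runs of any given size occur soon, whatever the initial configuration.

\begin{stat}{Lemma}
Let $h\geq1$. The orbit of every configuration contains a complete run of size $h$ which ends by the time $T_h=b^{h+1}$. Until the end of this run, the head stays within distance $4h+4$ of its initial place.
\end{stat}

\begin{proof}
As long as the size is at most $h$, the machine finishes the current run and returns to a larger block. This takes at most $\ell\sum_{j\leq h}b^j\leq2\ell b^h$ ticks and moves the head by at most $h+1$. We then have a size $j>h$, and there are three cases.

(a) The pass is odd and $i\leq h$. After at most $b^h$ ticks the head is at position $h$, and it calls a run of size $h$. It has moved by at most $h$.

(b) We have $i>h$. Within two steps there is a call, which leads to a tick of size at least $h$ and moves the head by at most $1$. Either a run of size $h$ starts, or we are in case (a).

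(c) The pass is even and $i\leq h$. After at most $b^h$ ticks the pass ends. Either a new pass starts and we are in case (a), or there is a return and we are in case (b). The head has moved by at most $h+1$.

The run of size $h$ takes at most $\ell b^h$ ticks and moves the head by at most $h$. In total there are at most $4\ell b^h$ ticks, hence at most $12\ell b^h+2\leq T_h$ steps.
\end{proof}

\subsection{}\label{phase}
The machine has a phase, which advances at each tick and depends very little on distant cells.

\begin{stat}{Lemma}
There is a map $s$ from configurations to $\Tm^k$ such that $s(F\omega)-s(\omega)$ is $\alpha'$ if $\omega$ is a tick, and $0$ otherwise. If $\omega$ and $\tilde\omega$ have the same pass, and the same first $n$ letters in each of their two words, then $\|s(\omega)-s(\tilde\omega)\|\leq C\theta^n$.
\end{stat}

\begin{proof}
The configurations with infinitely many markers in both words form a dense invariant set. It is enough to construct $s$ on this set, and to extend it by continuity.

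Set $\omega^0=\omega$, and let $\omega^{m+1}$ be the configuration just after the return which erases the near wall of $\omega^m$. Denote by $q_m,i_m,j_m$ the pass, position and size of $\omega^m$. Then $j_m$ is strictly increasing and $i_{m+1}\geq j_m$. By \ref{run}, the number of ticks from $\omega^m$ included to $\omega^{m+1}$ excluded is
\[
\rho_m=\sum_{p>q_m}P_p(j_m)+
\begin{cases}
P_{q_m}(i_m)&\text{if $q_m$ is even,}\\
P_{q_m}(j_m)-P_{q_m}(i_m)+1_{\{i_m=0\}}&\text{if $q_m$ is odd,}
\end{cases}
\]
where $p$ ranges in the list of $q_m$. The term $1_{\{i_m=0\}}$ can only contribute for $m=0$. By \eqref{small} we have $\|\rho_{m+1}\alpha'\|\leq C\theta^{j_m}$, so we can define $s(\omega)=-\sum_{m\geq0}\rho_m\alpha'$. The sequences attached to $\omega$ and to $F\omega$ eventually coincide, up to a shift of the index. This gives the first property.

For the second one, let $m$ be the first index such that $j_m\geq n$. The blocks of smaller index, together with their walls, lie in the part of the tape common to $\omega$ and $\tilde\omega$. So $m$ is also the first index such that $\tilde\jmath_m\geq n$, and the terms of index less than $m$ are the same in the two series. Moreover $q_m=\tilde q_m$, and the positions $i_m,\tilde\imath_m$ are either equal or both at least $n$. Hence $\|(\rho_m-\tilde\rho_m)\alpha'\|\leq C\theta^n$. The remainders of both series are also bounded by $C\theta^n$.
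\end{proof}

\section{Affine maps and pseudo-orbits}\label{affine}

\subsection{}\label{clock}
This section is devoted to the following estimate. Its point is that the left hand side is linear in the errors, while the right hand side is quadratic.

\begin{stat}{Proposition}
There exist finitely many invertible affine maps $g_a$ of some space $\Rm^n$, bounded open sets $U_a\subset\Rm^n$, compact sets $U'_a\subset U_a$, and a map $S_0:\Rm^n\to\Tm^k$ with the following properties.

i. There is a sequence $(\xi_t,a_t)_{t\in\Zm}$ such that $\xi_t\in U'_{a_t}$ and $\xi_{t+1}=g_{a_t}\xi_t$.

ii. Every sequence $(\xi_t,a_t)_{t\geq0}$ such that $\xi_t\in U_{a_t}$ satisfies
\[
\sum_{t\geq0}\|S_0(\xi_{t+1})-S_0(\xi_t)-\alpha'\|\leq C\sum_{t\geq0}|\xi_{t+1}-g_{a_t}\xi_t|^2.
\]
\end{stat}

In this section $|\cdot|$ is the supremum norm, and $x,y,z$ denote registers. We fix an integer $d\geq8$ so large that
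\begin{equation}\label{d}
\theta^{d/2}\leq b^{-37}.
\end{equation}

\subsection{}\label{code}
We code a word $A=A_0A_1\dots$ by the vector $X(A)\in\Rm^d$ with coordinates
\[
X(A)_m=\sum_{i\geq0}A_{m+id}\,b^{-i-1}\in[0,\tfrac1{19}],\qquad 0\leq m<d.
\]
Thus one digit of precision accounts for $d$ letters. We have $X(pA)=\pi_pX(A)$, where
\[
\pi_p(v_0,\dots,v_{d-1})=\big((p+v_{d-1})/b,\;v_0,\dots,v_{d-2}\big).
\]
The common linear part $\Pi$ of the maps $\pi_p$ satisfies $|\Pi^m|\leq b^{\lceil|m|/d\rceil}$ for all $m\in\Zm$.

We decode an arbitrary $v\in\Rm^d$ by the recursion $\dec(v)=p\,\dec(\pi_p^{-1}v)$, where $p$ is the letter nearest to $bv_0$, the smaller one in case of a tie. Then
\begin{equation}\label{push}
\dec(\pi_pv)=p\,\dec(v)\quad\text{if }|v_{d-1}|<1/2.
\end{equation}
Since $1/19+1/3<1/2$, we also have
\begin{equation}\label{stable}
|v-X(A)|\leq b^{-m}/3\quad\Longrightarrow\quad\text{$\dec(v)$ and $A$ have the same first $md$ letters.}
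\end{equation}

\subsection{}\label{instr}
A \emph{state} is a point $\xi=(e,x,y,z)$ of $\Rm^n$, $n=6d+1$, where $e\in\Rm$, $x=(x^A,x^B)\in\Rm^{2d}$ and $y,z\in\Rm^{2d}$. Its configuration is $\omega(\xi)=(q,\dec x^A,\dec x^B)$, where $q$ is the pass nearest to $e$. For a configuration $\omega=(q,A,B)$ we write $X(\omega)=(X(A),X(B))$.

For $\varepsilon\leq1/3$, let $\Gamma_\varepsilon$ be the set of states such that $|x|,|y|,|z|\leq\varepsilon$, that $e$ is within $\varepsilon$ of a pass, and that $bx^A_0$ and $bx^B_0$ are within $\varepsilon$ of letters. It is a disjoint union of compact boxes, labelled by this pass and these two letters. The label determines the rule which applies to $\omega(\xi)$, and whether $\omega(\xi)$ is a tick.

To each label we attach invertible affine maps, called \emph{instructions}. They translate $e$ by the difference between the new pass and the old one. With the notation of \ref{rules}, they act on the other registers as follows.
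\[
\begin{array}{lll}
(R1)&x\mapsto(x^B,\ \pi_q\pi_0^{-1}x^A),&(y,z)\mapsto(z,\ y);\\
(R2)&x\mapsto(\pi_0^{-1}x^B,\ \pi_qx^A),&(y,z)\mapsto(bz,\ (y+\nu)/b);\\
(R3)&x\mapsto x,&(y,z)\mapsto(y+\epsilon x,\ z);\\
(R4)&x\mapsto(\pi_p^{-1}x^B,\ \pi_0x^A),&(y,z)\mapsto(bz-\nu,\ y/b);\\
(R5)&x\mapsto(\pi_0\pi_p^{-1}x^B,\ x^A),&(y,z)\mapsto(z,\ y).
\end{array}
\]
Here $\epsilon=1$ if $q$ has rank $2$, $\epsilon=-1$ if $q$ has rank $4$, and $\epsilon=0$ otherwise. The vector $\nu$ is an arbitrary element of $\{0,\dots,\ell\}^{2d}$ in $(R2)$ when $q$ has rank $4$, and in $(R4)$ when $p$ has rank $3$. In these two cases the label has several instructions. In all other cases $\nu=0$.

An instruction $g$ is \emph{allowed} at $\xi\in\Gamma_{1/3}$ if it is attached to the label of $\xi$. In that case, by \eqref{push},
\begin{equation}\label{sim}
\omega(g\xi)=F\omega(\xi),
\end{equation}
and the action of $g$ on $x$ sends $X(\omega(\xi))$ to $X(F\omega(\xi))$. A \emph{pseudo-orbit} in $\Gamma_\varepsilon$ is a sequence of states $\xi_t\in\Gamma_\varepsilon$, together with instructions $g_t$ allowed at $\xi_t$. Its \emph{errors} are $\eta_t=|\xi_{t+1}-g_t\xi_t|$. It is an \emph{orbit} if they all vanish.

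Think of $x^A$ and $y$ as attached to the half-tape in front of the head, and of $x^B$ and $z$ as attached to the other half. Apart from the coupling in $(R3)$, the linear part of an instruction only depends on the motion of the head. When the head crosses a cell, the registers of the half-tape which loses this cell are multiplied by $\Pi^{-1}$ and $b$. Those of the other half-tape are multiplied by $\Pi$ and $b^{-1}$.

\subsection{}\label{check}
A run verifies as many digits of $x$ as its size.

\begin{stat}{Lemma}
Consider an orbit in $\Gamma_{1/3}$ whose configurations form a run of size $j$. Then $(x,y,z)$ has the same value at its two ends. If $\omega$ is the first configuration, this value satisfies $|x-X(\omega)|\leq b^{1-j}$.
\end{stat}

\begin{proof}
We argue by induction on $j$. The inner runs restore the registers. So a move from position $i-1$ to position $i$ in an odd pass has the effect
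\[
x\mapsto(\pi_0^{-1}x^A,\pi_0x^B),\qquad(y,z)\mapsto(by-\nu,\ z/b),
\]
and a move from $i$ to $i-1$ in an even pass has the inverse form. In particular $x$ and $z$ take the same values at each visit to position $0$.

Let $x$ and $y_0$ be the initial values of the first two of these registers. Let $\nu_i$ and $\nu'_i$ be the vectors used between the positions $i-1$ and $i$ in the passes of ranks $3$ and $4$. At the far wall, at the end of the passes of ranks $1$, $3$ and $5$, the register $y$ takes the values
\[
b^jy_0,\qquad b^jy_0+b^j\Big(x-\sum_{i=1}^jb^{-i}\nu_i\Big),\qquad b^jy_0+\sum_{i=1}^jb^{j-i}(\nu'_i-\nu_i).
\]
All three have norm at most $1/3$. The first and the third differ by an integer vector, so they are equal, and $y$ is restored at the end of the run.

Comparing the first two values gives $|x-\sum b^{-i}\nu_i|\leq\frac23b^{-j}$. The sum is the code of a pair of words. For $j\geq 1$, \eqref{stable} shows that these words agree with those of $\omega$ on their first $(j-1)d$ letters. Hence $|x-X(\omega)|\leq\frac23b^{-j}+\frac1{19}b^{1-j}\leq b^{1-j}$. For $j=0$ this bound is obvious.
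\end{proof}

\subsection{}\label{exist}
Conversely, a correctly coded tape passes all the verifications.

\begin{stat}{Lemma}
There is a bi-infinite orbit in $\Gamma_{1/5}$.
\end{stat}

\begin{proof}
Let $\omega=(q,A,B)$ be the first configuration of a run of size $j$. Take $e=q$, $x=X(\omega)$, and assume, coordinate by coordinate, that
\begin{equation}\label{clean}
0\leq y_0\leq b^{-j}/10,\qquad0\leq z_0\leq1/10.
\end{equation}
We claim that the run can be followed by an orbit in $\Gamma_{1/5}$ starting from $(e,x,y_0,z_0)$. The register $x$ will always be the code of the current configuration, so only $y$ and $z$ have to be controlled.

We argue by induction on $j$, and take for $\nu_i=\nu'_i$ the vector of the $i$-th digits of $x$ in base $b$. The inner runs restore the registers, by \ref{check}. At position $i$, the register $z$ is $z_i=b^{-i}z_0$, and the register $y$ is $y_i=b^iy_0+r_i$ with $0\leq r_i\leq1/19$. Indeed $r_i$ is the tail of $x$ after $i$ digits in the passes of ranks $3$ and $4$, and zero in the others. These values are less than $1/5$. An inner run of size $i<j$ starts with the registers $(z_i,y_i)$. They satisfy \eqref{clean} with $i$ in place of $j$, because $1/(10b)+1/19\leq1/10$. This proves the claim.

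There are thus arbitrarily long orbits in the compact set $\Gamma_{1/5}$. Since there are finitely many instructions, a diagonal argument gives a bi-infinite one.
\end{proof}

\subsection{}\label{confine}
We set $\varepsilon_h=b^{-18h-20}$. What matters in the next statement is that the exponents do not depend on $d$.

\begin{stat}{Lemma}
Let $h\geq1$, and let $(\xi_t)_{t\geq 0}$ be a pseudo-orbit in $\Gamma_{1/4}$ such that $\eta_t\leq\varepsilon_h$ for $0\leq t<T_h$. Then the register $x$ of $\xi_0$ is within distance $b^{3-h/2}$ of $X(\omega(\xi_0))$.
\end{stat}

\begin{proof}
Put $\omega_t=F^t\omega(\xi_0)$ and $H=4h+4$. Let $T\leq T_h$ be the end of the run of size $h$ given by \ref{often}. Define $\bar\xi_0=\xi_0$ and $\bar\xi_{t+1}=g_t\bar\xi_t$. We prove by induction that, for $t\leq T$,
\[
\omega(\bar\xi_t)=\omega_t\quad\text{and}\quad|\xi_t-\bar\xi_t|\leq\frac1{12b}.
\]
The inequality implies that $\bar\xi_t$ is in $\Gamma_{1/3}$, with the same label as $\xi_t$.

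Assume that both properties hold up to the time $t<T$. Then $g_t$ is allowed at $\bar\xi_t$, so $\omega(\bar\xi_{t+1})=\omega_{t+1}$ by \eqref{sim}. The instructions $g_0,\dots,g_t$ follow the rules applied to $\omega_0,\dots,\omega_t$, and the head moves by at most $2H$ between any two of these times. Consider the linear part of a product of consecutive instructions among them. By the end of \ref{instr}, its diagonal blocks on $x$ and on $(y,z)$ have norm at most $b^{2H}$. Its remaining block, from $x$ to $(y,z)$, is a sum of at most $T_h$ terms of norm at most $b^{4H}$. So the whole linear part has norm at most $2T_hb^{4H}$, and
\[
|\xi_{t+1}-\bar\xi_{t+1}|\leq2T_h^2b^{4H}\varepsilon_h=2b^{-2}\leq\frac1{12b}.
\]
This completes the induction.

Thus $(\bar\xi_t)_{t\leq T}$ is an orbit in $\Gamma_{1/3}$ which contains a run of size $h$. By \ref{check}, we have $|\bar x_t-X(\omega_t)|\leq b^{1-h}$ at the start of this run. The difference $\bar x_t-X(\omega_t)$ evolves by the linear parts of the instructions. Going back to time $0$ multiplies its norm by at most $b^{\lceil H/d\rceil}\leq b^{2+h/2}$.
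\end{proof}

\subsection{}
We can now prove Proposition \ref{clock}. Set $S_0(\xi)=s(\omega(\xi))$, and let $(\xi_t)_{t\geq0}$ be a pseudo-orbit in $\Gamma_{1/4}$. For $t\geq1$, define
\[
\varrho_t=\|S_0(\xi_t)-S_0(g_{t-1}\xi_{t-1})\|.
\]
We claim that
\begin{equation}\label{sum}
\sum_t\varrho_t\leq C\sum_t\eta_t^2.
\end{equation}

Suppose that $\eta_{t'}\leq\varepsilon_h$ for all $t'$ in the window $[t-1,t+T_h[$, with $h\geq10$. By \ref{confine}, the registers $x$ of $\xi_t$ and of $g_{t-1}\xi_{t-1}$ are both within $2b^{3-h/2}$ of $X(\omega(\xi_t))$. By \eqref{stable}, the two configurations have the same first $(\lfloor h/2\rfloor-4)d$ letters in each word. They also have the same pass. Hence $\varrho_t\leq Cb^{-37h}$, by \ref{phase} and \eqref{d}.

If $\varrho_t\neq0$, then $\eta_{t-1}\neq0$. So there is a least $h\geq1$ for which the window $[t-1,t+T_h[$ contains a time $t'$ with $\eta_{t'}>\varepsilon_h$. For this $h$ we have $\varrho_t\leq Cb^{-37h}$. This follows from the previous paragraph applied to $h-1$ if $h>10$, and from $\varrho_t\leq1/2$ otherwise. A given pair $(t',h)$ arises in this way from at most $T_h+1$ values of $t$. Therefore
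\[
\sum_t\varrho_t\leq C\sum_{t'}\ \sum_{h:\,\varepsilon_h<\eta_{t'}}T_hb^{-37h}
\leq C\sum_{t'}\ \sum_{h:\,\varepsilon_h<\eta_{t'}}\varepsilon_h^2
\leq C\sum_{t'}\eta_{t'}^2,
\]
which is \eqref{sum}.

It remains to count time in ticks. Let the index $a$ range over the sequences of one, two or three labelled instructions, in which the first label is that of a tick and the others are not. Let $g_a$ be their composition. Let $U_a$ be the set of states from which these instructions are successively applied in the interiors of the corresponding boxes of $\Gamma_{1/4}$. Define $U'_a$ in the same way with the closed boxes of $\Gamma_{1/5}$.

Cutting the orbit of \ref{exist} at its ticks gives \emph{i}. A sequence as in \emph{ii} unfolds into a pseudo-orbit in $\Gamma_{1/4}$, with the same non-zero errors and with exactly one tick for each index $t$. By \eqref{sim} and \ref{phase}, we have $S_0(g_a\xi)=S_0(\xi)+\alpha'$ on $U_a$. So \emph{ii} follows from \eqref{sum}. \qed

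\section{An analytic flow}\label{flow}

\subsection{}\label{propflow}
We fix a function $\chi:\Tm\to\Rm$ of integral $1$, supported in $[1/12,5/12]$, which is the square of a smooth function. We shall construct a closed connected analytic manifold
\[
\mM=(\Rm/D\Zm)\times\mathcal F\times\Tm,
\]
whose first and last coordinates are denoted by $\tau$ and $w$, and a vector field $Y$ on $\mM$ with flow $\phi_t$. Given any Riemannian metric, we define the energy of an absolutely continuous curve by
\[
\mE(\gamma)=\int|\dot\gamma-Y(\gamma)|^2+\chi(w(\gamma))\,dt.
\]
Let $K$ be the compact set of points whose whole orbit lies in $\{\chi(w)=0\}$.

\begin{stat}{Proposition}
One can choose $\mM$ and an analytic vector field $Y$ with the following properties.

i. We have $d\tau(Y)=1$ everywhere, and $dw(Y)\geq1$ where $w$ is in the support of $\chi$.

ii. The set $K$ is not empty, and there is a map $S:K\to\Tm^k$ such that $S\circ\phi_t=S+t\alpha$.

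iii. Every curve $\gamma$ going from $p\in K$ to $p'\in K$ satisfies
\[
\Big\|S(p')-S(p)-\alpha\int_\gamma d\tau\Big\|\leq C\,\mE(\gamma).
\]
\end{stat}

We recall that a closed analytic manifold embeds analytically in a Euclidean space \cite{Mor}. So it carries analytic metrics, and its continuous functions and vector fields are uniform limits of analytic ones.

\subsection{}
Let $\mathcal B$ be a closed orientable analytic surface whose genus is the number of indices $a$ in \ref{clock}. Its fundamental group maps onto the free group on these indices, hence onto the group generated by the maps $g_a$. This group acts analytically on the projective space $\Rm P^n\supset\Rm^n$. We let $\mathcal F\to\mathcal B$ be the associated flat bundle with fibre $\Rm P^n$.

Over an open disc $\mathcal D\subset\mathcal B$, parallel transport identifies $\mathcal F$ with $\mathcal D\times\Rm P^n$. For each $a$, there is a homotopy class $\Lambda_a$ of paths with endpoints in $\mathcal D$, along which parallel transport is exactly $g_a$.

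\subsection{}\label{horse}
Choose smooth coordinates which identify $\mathcal D$ with the plane. Choose disjoint closed intervals $I_a\subset\,]-1,1[$, and set $R_a=I_a\times[-1,1]$. There is a smooth $D$-periodic vector field on $\mathcal B$ with the following two properties. Its period map sends $R_a$ onto $[-2,2]\times I_a$ by an affine map which is increasing in each coordinate. Its trajectories issued from $R_a$, followed for one period, are in the class $\Lambda_a$. To obtain it, shrink the rectangles to small discs, carry these discs one at a time along the required paths, expand them to their final shapes, and extend this isotopy.

We replace this vector field by a uniformly close analytic $D$-periodic one, with period map $f$. There are disjoint open neighbourhoods $R'_a$ of the rectangles, relatively compact in $\mathcal D$ as are their images, from which the trajectories are still in the class $\Lambda_a$. Moreover $f(R_a)\subset\Rm\times\,]-1,1[$, and $f$ sends the two vertical sides of $R_a$ to opposite sides of the square $[-1,1]^2$, outside it. So every path which crosses the square from left to right has a subpath in $R_a$ whose image crosses the square. By induction and compactness, for every sequence $(a_t)_{t\in\Zm}$ there is an orbit of $f$ which visits the rectangles $R_{a_t}$ in this order.

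We lift the analytic vector field horizontally to $\mathcal F$ and add $\partial_\tau$. This gives an analytic vector field $Y_0$ on $(\Rm/D\Zm)\times\mathcal F$. Its return map to $\{\tau=0\}$ is
\begin{equation}\label{return}
(\zeta,\xi)\longmapsto(f(\zeta),g_a\xi)\qquad\text{for }\zeta\in R'_a.
\end{equation}
The approximation has not changed the maps $g_a$, because they only depend on homotopy classes.

Put $\mathcal U=\bigcup_aR'_a\times U_a\subset\mathcal F$. The sequence of \ref{clock}.\emph{i} lifts to an orbit of \eqref{return} in $\bigcup_aR_a\times U'_a$. So $Y_0$ has a non-empty compact invariant set $K_0$ whose trace on $\{\tau=0\}$ is contained in $\mathcal U$.

\subsection{}
The last coordinate $w$ serves to detect the orbits which leave $\mathcal U$. Consider the set swept out during the time interval $[0,D]$ by the orbits of $Y_0$ issued from $\{0\}\times(\mathcal F\setminus\mathcal U)$. It is compact and disjoint from $K_0$. We choose an analytic function $\psi\geq0$ which is at least $5$ on this set and at most $1$ on $K_0$. We define
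\[
Y=Y_0+\big(2\sin2\pi w+\psi\big)\,\partial_w.
\]
Property \emph{i} is clear. The set $K_0\times[1/2,3/4]$ is positively invariant. It therefore contains a whole orbit, and $K$ is not empty.

An orbit issued from $\{0\}\times(\mathcal F\setminus\mathcal U)\times\Tm$ satisfies $\dot w\geq3$ during the time interval $[0,D]$, so $w$ makes a full turn. By compactness there is $\delta_0>0$ such that, for $p\in\{\tau=0\}$,
\begin{equation}\label{guard}
\int_0^D\chi(w(\phi_tp))\,dt<\delta_0\quad\Longrightarrow\quad p\in\{0\}\times\mathcal U\times\Tm.
\end{equation}
In particular each point $p$ of $K\cap\{\tau=0\}$ has the form $(0,\zeta,\xi,w)$ with $(\zeta,\xi)\in\mathcal U$, and we set $S(p)=S_0(\xi)$. By \eqref{return} and \ref{clock}.\emph{ii} we have $S(\phi_Dp)=S(p)+D\alpha$. So $S$ extends to $K$ by the formula $S(\phi_tp)=S(p)+t\alpha$, which proves \emph{ii}.

\subsection{}
We finally prove \emph{iii}. Its left hand side is at most $1/2$, so we may assume that $\mE(\gamma)$ is less than a small constant. Prolonging $\gamma$ by pieces of orbits in $K$ changes neither side. We prolong it backward until a time $t_0$ at which $\tau=0$, and forward indefinitely. We lift $\tau(\gamma)$ to a real function vanishing at $t_0$. Let $t_j$ be the first time at which this function equals $jD$, and let $\mE_j$ be the energy of $\gamma$ on $[t_j,t_{j+1}]$.

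Since $d\tau(Y)=1$ and the energy is small, the Cauchy--Schwarz inequality gives first $t_{j+1}-t_j\leq2D$, and then $|t_{j+1}-t_j-D|\leq C\mE_j^{1/2}$. By Gronwall's lemma, on $[t_j,t_{j+1}]$ the curve stays within distance $C\mE_j^{1/2}$ of the orbit issued from $\gamma(t_j)$. Therefore
\[
\dist\big(\gamma(t_{j+1}),\phi_D\gamma(t_j)\big)\leq C\mE_j^{1/2},
\]
and the hypothesis of \eqref{guard} holds at $\gamma(t_j)$. So $\gamma(t_j)=(0,\zeta_j,\xi_j,w_j)$ with $\zeta_j\in R'_{a_j}$ and $\xi_j\in U_{a_j}$ for some index $a_j$. By \eqref{return} we have $|\xi_{j+1}-g_{a_j}\xi_j|^2\leq C\mE_j$. Proposition \ref{clock} now gives
\[
\|S_0(\xi_j)-S_0(\xi_0)-jD\alpha\|\leq C\,\mE(\gamma).
\]
For large $j$ the point $\gamma(t_j)$ is on the orbit of $p'$, and this is the required inequality. \qed

\section{Calculus of variations and Burgers equation}\label{burgers}

\subsection{}\label{embed}
We first realize $Y$ as a time-periodic gradient flow on a torus. We use two classical results. A closed analytic Riemannian manifold has an analytic isometric embedding in a Euclidean space \cite{Nash,GJ}. Next, let $\Sigma$ be a closed analytic submanifold of a torus. By Cartan's theorems A and B \cite{Ca}, analytic functions on $\Sigma$ extend analytically to the torus, and $\Sigma$ is the common zero set of finitely many analytic functions whose differentials span its conormal bundle.

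Choose an analytic metric $g$ on $\mM$ for which $Y$ is orthogonal to $\ker d\tau$. Multiply it by a constant so large that $g-dw^2$ is positive definite, and embed $(\mM,g-dw^2)$ isometrically in some $\Rm^{N'}$. A line of irrational slope is an injective isometric immersion of $\Rm$ in $\Tm^2$, so $\Rm^{N'}$ has such an immersion in $\Tm^{2N'}$. For each $N>2N'$ we obtain an analytic isometric embedding
\[
\iota:(\mM,g)\longrightarrow\Tm^N
\]
whose first coordinate is $w$, and whose other coordinates lift to real functions. We identify $\mM$ with its image $\Sigma\subset\Tm\times\Tm^N$ under the map $(\tau\bmod1,\iota)$.

Let $f_1,\dots,f_m$ be analytic equations of $\Sigma$ as above, and set $W=\sum f_i^2$. This function is comparable to $\dist(\cdot,\Sigma)^2$. The submanifold $\Sigma$ is transverse to the time slices, so the spatial gradients $\nabla f_i$ span the normal bundle of each slice $\Sigma_t\subset\Tm^N$. By the choice of $g$, the vector $d\iota(Y)$ is normal to $\Sigma_t$. Hence $d\iota(Y)=\sum a_i\nabla f_i$ on $\Sigma$. The coefficients $a_i$ of least Euclidean norm are analytic, because the family $(\nabla f_i)$ has constant rank. We extend them analytically to $\Tm\times\Tm^N$ and set $\Phi=\sum a_if_i$. The vector field $(1,\nabla\Phi)$ is then tangent to $\Sigma$, where it coincides with $Y$.

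The potential of Theorem \ref{main} is the analytic function
\[
V=-\partial_t\Phi-\tfrac12|\nabla\Phi|^2-W.
\]

\subsection{}\label{gauge}
The Lagrangian associated to $(HJc)$ is
\[
L_c=\tfrac12|v|^2-c\cdot v-V=\tfrac12|v-\nabla\Phi|^2+W-c\cdot v+(\partial_t\Phi+v\cdot\nabla\Phi).
\]
We take $O=\{c:\ c_1<0,\ |c|<c_0\}$, with $c_0$ small.

\begin{stat}{Lemma}
For each $c\in O$, there are a smooth function $G$ on $\Tm\times\Tm^N$ and a constant $\kappa_0>0$ such that the Lagrangian $L=L_c-\partial_tG-v\cdot\nabla G$ vanishes along the orbits of $K$ and satisfies
\[
L\geq\kappa_0\big(|v-\nabla\Phi|^2+W+\chi(x_1)\big).
\]
\end{stat}

\begin{proof}
The form $dx_1$ is cohomologous to $\chi(x_1)dx_1$. For $j\geq2$, the form $dx_j$ is exact near $\Sigma$. It is therefore cohomologous, on $\Tm\times\Tm^N$, to a smooth form $\mu_j$ which vanishes near $\Sigma$. So we can choose $G$ such that
\[
L=\tfrac12|v-\nabla\Phi|^2+W+\mu(1,v),\qquad\mu=|c_1|\,\chi(x_1)dx_1-\sum_{j\geq2}c_j\mu_j.
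\]
This Lagrangian vanishes along the orbits of $K$, and
\[
L\geq\tfrac14|v-\nabla\Phi|^2+W+\mu(1,\nabla\Phi)-|\mu|^2.
\]
By \ref{propflow}.\emph{i}, there is a neighbourhood of $\Sigma$, independent of $c$, on which the forms $\mu_j$ vanish and $\chi\,\partial_{x_1}\Phi\geq\chi/2$. In this neighbourhood $\mu(1,\nabla\Phi)-|\mu|^2\geq|c_1|\chi/4$ if $c_0$ is small. Outside it, $W$ is bounded below by a positive constant and $\mu=O(c_0)$. So the inequality holds everywhere if $c_0$ is small enough.
\end{proof}

We fix $c\in O$. For $s<t$, let $\mA_{s,t}(x,x')\geq0$ be the minimal action of $L$ from $x$ at time $s$ to $x'$ at time $t$. The Lax--Oleinik operators are
\[
\mT_{s,t}u(x')=\inf_x\big(u(x)+\mA_{s,t}(x,x')\big),\qquad\mT=\mT_{0,1}.
\]
We use the following standard facts; see \cite{Fbook,Be1}. A function $u+G$ is a viscosity solution of $(HJc)$ if and only if $u_t=\mT_{s,t}u_s$ for all $s<t$. Minimizers exist, and they solve the equation $\ddot x=-\nabla V$. The functions $\mA_{s,t}$ with $t-s\geq1$ are uniformly Lipschitz and semi-concave, and so are the functions $\mT_{s,t}u$. For uniformly semi-concave functions, uniform convergence implies the convergence of the gradients in $L^1$.

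\subsection{}\label{key}
Let $\tilde K\subset\Rm\times\Tm^N$ be the lift of $K$. On this set we define $\sigma(t,p)=S(t,p)-t\alpha$. The map $\sigma$ is constant along orbits, and $\sigma(t+1,p)=\sigma(t,p)-\alpha$. In particular the set of values of $\sigma(0,\cdot)$ is invariant under the rotation by $\alpha$, hence dense in $\Tm^k$.

\begin{stat}{Proposition}
There is $\kappa>0$ such that, for all $(s,p)$ and $(t,p')$ in $\tilde K$ with $s<t$,
\[
\mA_{s,t}(p,p')\geq\kappa\,\|\sigma(t,p')-\sigma(s,p)\|.
\]
\end{stat}

\begin{proof}
Let $x(\cdot)$ be a curve from $p$ to $p'$. We may assume that its action is less than a small constant. Fix a tubular neighbourhood of $\Sigma$, with a smooth retraction $\varpi$ onto $\Sigma$. Away from a smaller neighbourhood, Lemma \ref{gauge} bounds $L$ from below by a positive multiple of $|(1,v)|$. So leaving the tube costs a definite amount of action, and the graph of the curve stays inside it.

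Let $\gamma(t')=\varpi(t',x(t'))$. The vector $d\varpi(1,\nabla\Phi)-Y\circ\varpi$ vanishes on $\Sigma$, and $\sqrt\chi$ is Lipschitz. Hence
\[
|\dot\gamma-Y(\gamma)|^2+\chi(w(\gamma))\leq C\big(|\dot x-\nabla\Phi|^2+W+\chi(x_1)\big)\leq CL.
\]
The curve $\gamma$ is homotopic, with fixed endpoints, to the graph of $x(\cdot)$, so $\int_\gamma d\tau=t-s$. We conclude by \ref{propflow}.\emph{iii}.
\end{proof}

\subsection{}\label{qp}
We now prove part \emph{i} of Theorem \ref{main}. For $\varphi\in\Tm^k$, define
\[
u^\varphi(t,x)=\inf\big\{\kappa\|\sigma(s,p)-\varphi\|+\mA_{s,t}(p,x):\ (s,p)\in\tilde K,\ s<t\big\}.
\]
These functions are non-negative, uniformly bounded, and $\kappa$-Lipschitz in $\varphi$. A curve can be prolonged backward along $\tilde K$ at no cost and without changing $\sigma$. So the infimum is unchanged if $s$ is required to be less than any given number. It follows that $u^\varphi_t=\mT_{t',t}u^\varphi_{t'}$ for $t'<t$. Thus $u^\varphi+G$ is a viscosity solution of $(HJc)$, and it is uniformly Lipschitz. The definition also gives $u^\varphi(t+1,x)=u^{\varphi+\alpha}(t,x)$. Therefore
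\[
\Psi(\varphi,t,x)=u^{\varphi-t\alpha}(t,x)+G(t,x)
\]
is Lipschitz and $1$-periodic in $t$, and $\Psi(\varphi+t\alpha,t,x)=u^\varphi(t,x)+G(t,x)$.

By Proposition \ref{key} and the triangle inequality, we have $u^\varphi=\kappa\|\sigma-\varphi\|$ on $\tilde K$. Since the values of $\sigma(0,\cdot)$ are dense, the oscillation of $u^\varphi_0-u^{\varphi'}_0$ is exactly $2\kappa\|\varphi-\varphi'\|$. So the continuous map $\varphi\mapsto c+\nabla\Psi(\varphi,0,\cdot)\in L^1$ is injective, and it is the required embedding. \qed

\subsection{}
For part \emph{ii}, we reverse time and define
\[
v^\varphi(t,x)=\inf\big\{\mA_{t,s}(x,p)+\kappa\|\sigma(s,p)-\varphi\|:\ (s,p)\in\tilde K,\ s>t\big\}.
\]
As in \ref{qp}, this function is bounded and Lipschitz in all its variables, it equals $\kappa\|\sigma-\varphi\|$ on $\tilde K$, and $v^\varphi_{t+1}=v^{\varphi+\alpha}_t$. For $t<t'$ it satisfies
\begin{equation}\label{dp}
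v^\varphi(t,x)=\min_{x'}\big(\mA_{t,t'}(x,x')+v^\varphi(t',x')\big).
\end{equation}
The function $v=\min_\varphi v^\varphi$ also satisfies \eqref{dp}. It is $1$-periodic in $t$ and vanishes on $\tilde K$.

To each $u\in C^0(\Tm^N)$ we attach the continuous function on $\Tm^k$
\[
m_u(\varphi)=\min_x\big(u(x)+v^\varphi(0,x)\big).
\]
The map $u\mapsto m_u$ is $1$-Lipschitz and commutes with the addition of constants. By \eqref{dp},
\begin{equation}\label{equiv}
m_{\mT u}(\varphi)=m_u(\varphi-\alpha).
\end{equation}
Let $\mathcal G_0$ be the set of functions $u$ such that $m_u$ is invariant under no non-zero translation.

\begin{stat}{Lemma}
The set $\mathcal G_0$ is open in $C^0$, and $\mathcal G_0\cap C^\infty$ is dense in $C^\infty$.
\end{stat}

\begin{proof}
A non-zero element of $\Tm^k$ has a multiple at distance at least $1/4$ from $0$. So if $u\notin\mathcal G_0$, then $m_u$ has a period at distance at least $1/4$ from $0$. This property passes to uniform limits, which proves openness.

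Let $u$ be smooth, and let $x_0$ be a minimum point of $u+v_0$. After adding to $u$ a small smooth non-negative function which vanishes only at $x_0$, we may assume that $x_0$ is the only minimum point. We show that $m_u$ then has a single minimum point, so that $u\in\mathcal G_0$.

Let $\varphi$ be a minimum point of $m_u$. Then $u+v^\varphi_0$ attains its minimum at $x_0$, and $v^\varphi(0,x_0)=v(0,x_0)$. By \eqref{dp}, there is a minimizing curve $\gamma:[0,\infty[\,\to\Tm^N$ with $\gamma(0)=x_0$ such that, for all integers $n\geq1$,
\[
v(0,x_0)=\int_0^nL(t,\gamma,\dot\gamma)\,dt+v^\varphi(n,\gamma(n)).
\]
The restriction of $\gamma$ to $[0,1]$ minimizes $u(\gamma(0))+\int_0^1L$ among the curves with the same final point. Hence $\partial_vL(0,x_0,\dot\gamma(0))=\nabla u(x_0)$. This determines $\dot\gamma(0)$, so the curve $\gamma$ is the same for all minimum points $\varphi$. Comparing the equality above with \eqref{dp} for $v$, we get
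\[
v^{\varphi+n\alpha}(0,\gamma(n))=v^\varphi(n,\gamma(n))\leq v(0,\gamma(n)).
\]

The total action of $\gamma$ is finite. By Lemma \ref{gauge}, every limit of the translates $\gamma(n+\cdot)$ is an orbit of $\nabla\Phi$ along which $W$ and $\chi(x_1)$ vanish, that is, an orbit of $K$. Take a subsequence along which $\gamma(n)\to p$ and $n\alpha\to\varphi_\infty$. Then $(0,p)\in\tilde K$, and the last inequality becomes $\kappa\|\sigma(0,p)-\varphi-\varphi_\infty\|\leq0$. This determines $\varphi$.
\end{proof}

\subsection{}
We set $\mathcal G=\mathcal G_0+G_0$, where $G_0=G(0,\cdot)$. Let $u_0=u+G_0$ with $u\in\mathcal G_0$. The sequence $\mT^nu$ stays at bounded distance from $u^\varphi_n$, so it is bounded and relatively compact in $C^0$. Let $\Omega_0$ be the set of its limit points.

By \eqref{equiv}, for each $u'\in\Omega_0$ the function $m_{u'}$ is a translate $m_u(\cdot-\pi(u'))$ of $m_u$. The point $\pi(u')\in\Tm^k$ is unique because $u\in\mathcal G_0$. By compactness $\pi$ is continuous. It satisfies $\pi\circ\mT=\pi+\alpha$, so it is onto.

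The map $u'\mapsto c+\nabla(u'+G_0)$ is a continuous surjection from $\Omega_0$ to $\Omega(y)$ which sends $\mT$ to $E$. It is injective: $\min m_{u'}$ is constant on $\Omega_0$, so two distinct elements of $\Omega_0$ cannot differ by a constant. It is thus a conjugacy, and Theorem \ref{main} is proved. \qed

\subsection{}
We end with the proof of Corollary \ref{cor}. We run two copies of the clock and compare their phases. On $\mM$, endowed with an analytic metric, consider the Lagrangian $|v-Y|^2+\varepsilon\,dw(v)$. It differs by an exact form from
\[
L'=|v-Y|^2+\varepsilon\chi(w)\,dw(v).
\]
By \ref{propflow}.\emph{i}, we have $L'\geq\frac12|v-Y|^2+\frac\varepsilon2\chi(w)$ for small $\varepsilon>0$. Moreover $L'$ vanishes along the orbits of $K$.

Let $\mM_2=\{(p,p')\in\mM\times\mM:\tau(p)=\tau(p')\}$. On this closed connected analytic manifold, the sum of the two copies of $|v-Y|^2+\varepsilon\,dw(v)$ is an autonomous analytic Tonelli Lagrangian. Exact forms change neither the Aubry set nor $\delta$, so we can work with the sum of the two copies of $L'$. Its critical value is zero.

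On $K_2=\mM_2\cap(K\times K)$, define $\Delta(p,p')=S(p)-S(p')$. The two components of a curve in $\mM_2$ have the same integral of $d\tau$. So \ref{propflow}.\emph{iii} gives
\begin{equation}\label{lip}
\|\Delta(a)-\Delta(a')\|\leq C\,\delta(a,a')\qquad\text{for }a,a'\in K_2.
\end{equation}

Let $p\in K$ be a recurrent point of $\phi_D$, and set $a_n=(p,\phi_{nD}p)$ for $n\in\Zm$. Each $a_n$ is recurrent for the diagonal flow, whose orbits in $K_2$ have zero action. So the orbit of $a_n$ lies in the Aubry set and represents a single point of the Mather quotient. The orbits of $a_n$ and $a_{n+m}$ contain the points $(\phi_{-nD}p,p)$ and $(\phi_{-nD}p,\phi_{mD}p)$. Since $\delta$ is Lipschitz,
\[
\delta(a_n,a_{n+m})\leq C\dist(p,\phi_{mD}p)\qquad\text{for all }n.
\]

Choose integers $m_i\geq1$ such that $\phi_{m_iD}p\to p$. Let $Z_i$ be the closure, in the Mather quotient, of the set of classes of the points $a_{jm_i}$, $j\in\Zm$. Any two points of $Z_i$ are joined by a chain in $Z_i$ whose steps are at most $\varepsilon_i$, with $\varepsilon_i\to0$. By \eqref{lip}, $\Delta$ defines a Lipschitz map on the image of $K_2$ in the quotient. It sends $Z_i$ onto $\Tm^k$, because the points $\Delta(a_{jm_i})=-jm_iD\alpha$ are dense. A Hausdorff limit of the sets $Z_i$ is therefore compact, connected, and mapped onto $\Tm^k$ by $\Delta$. \qed

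\end{document}
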